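\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\lambda}

\title{Monomer deconfinement for non-planar dimers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study perfect matchings of the square lattice in which both diagonals of every plaquette may also be used, with weight $\la$. This graph is neither planar nor bipartite. In 2006, Sandvik and Moessner found numerically that an arbitrarily small fraction of diagonal dimers makes dimer correlations decay exponentially and deconfines the monomers. We prove both statements for all sufficiently small $\la>0$. The correlation length is at most of order $1/\la$, and the monomer-monomer correlation converges exponentially fast, in every direction, to a strictly positive constant. The proof writes the toroidal partition functions in terms of four non-Gaussian Grassmann integrals, and then deduces the behavior of the monomers from these partition functions alone.
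\end{abstract}
\maketitle

\section{Introduction}

Close-packed dimers in two dimensions form two different kinds of liquid, which are distinguished by the cost of separating two monomers. On the square lattice, dimer correlations decay like $|x|^{-2}$, and the correlation of two monomers of opposite color decays like $|x|^{-1/2}$ \cite{FS,Du}. The monomers are then said to be confined. On the triangular lattice, dimer correlations decay exponentially and the monomer correlation has a positive limit \cite{FMS,BE,BB}. The monomers are \emph{deconfined}, and the model is the standard classical example of a $\Z_2$ liquid. The rigorous results on its monomers rest on planarity, which turns their correlation into a block Toeplitz determinant.

The simplest way to break the bipartiteness of the square lattice while keeping its symmetries is to allow dimers on both diagonals of each plaquette. This destroys planarity. Sandvik and Moessner \cite{SM} simulated the resulting model and concluded that an arbitrarily small fraction of diagonal dimers produces exponential decay and deconfinement. Yao and Kivelson \cite{YK} met first- and second-neighbor dimers again in the ground states of quantum dimer models. They described them by interacting Grassmann fields and argued perturbatively that correlations are short-ranged. To our knowledge, neither of the two predictions of \cite{SM} has been proved.

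In this paper we prove both. Our starting point is the idea of Giuliani, Renzi and Toninelli \cite{GRT} for weakly non-planar \emph{bipartite} graphs. Dimers that violate planarity are re-paired locally into planar ones, and the sign of this operation is also local. The exponentially many Pfaffians required by the genus of the graph can therefore be replaced by four Grassmann integrals with a local interaction. In \cite{GRT} this is used to show that the critical phase survives. We use it to control a perturbation that destroys the critical phase.

Two further steps are needed. The first concerns the mass. The model at $\la=0$ has no gap to perturb around, so we put the quadratic contribution of the diagonals into the reference Gaussian measure. As for the triangular lattice \cite{FMS}, this creates a mass of order $\la$. What remains is a quartic term of order $\la^2$, and a single-scale expansion then converges.

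The second step is the main novelty. A pair of distant monomers is not a local Grassmann observable, since it changes the signs of the action along a line joining them. It is therefore out of reach of the expansion. We instead use the expansion only for partition functions on rectangular tori, and argue as follows.
\begin{enumerate}
\item The partition functions show that the transfer matrix, which is symmetric, has two almost equal leading eigenvalues followed by a gap.
\item Computing one monomer correlation with the horizontal and with the vertical transfer matrix shows that it approaches a constant exponentially fast.
\item The four winding parities are almost equally likely. This forces long loops in the superposition of two independent matchings, so that the monomer correlation on a torus of side $L$ is somewhere at least $c/L$ at distance of order $L$. Hence the constant is not zero.
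\end{enumerate}

\subsection{The broader context: long-range order of monomers}

In dimension at least three, positivity of monomer correlations on cubic lattices follows from infrared bounds \cite{SS,Ta}. These bounds are not integrable in two dimensions. There, Basor and Ehrhardt \cite{BE} computed the limit of the monomer correlation along a row of the square lattice with \emph{one} diagonal per plaquette, and Basor and Bleher \cite{BB} obtained the rate of convergence. The recent work \cite{Xu} on the gap of quantum dimer models also concerns the triangular lattice. For non-integrable dimers, the results of \cite{GMT17,GMT20,GRT,GMRT} concern bipartite graphs, and do not include monomer correlations.

Several of our tools are classical. The transfer matrix for dimers goes back to Lieb \cite{Li}, and its symmetry is a form of the reflection positivity used in \cite{HL79,SS}. The use of toroidal partition functions to locate the leading eigenvalues of a transfer matrix is familiar from finite-size scaling \cite{BI}. The switching argument that relates loops to monomers is standard for double dimers; see for instance \cite{QT}.

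\subsection*{Organization of the article}
Section \ref{sec:model} defines the model and states the results. Section \ref{sec:grass} derives the Grassmann representation. Section \ref{sec:main} proves Theorems \ref{th:1} and \ref{th:2}, assuming a sharp estimate on toroidal partition functions. That estimate is proved in Section \ref{sec:exp}. Section \ref{sec:press} proves Theorem \ref{th:3}.

\section{Model and results}\label{sec:model}

\subsection{The square lattice with both diagonals}

Let $\Lambda=(\Z/L_1\Z)\times(\Z/L_2\Z)$, with $L_1,L_2\ge4$ even, and put $\ell=\min(L_1,L_2)$. We write $|x|$ for the $\ell^\infty$ distance from $x$ to the origin, in $\Lambda$ or in $\Z^2$. Two sites are joined by an edge when $|x-y|=1$. The edge has weight
\[
t_{xy}=\begin{cases}1&\text{if }x-y\in\{\pm e_1,\pm e_2\},\\ \la&\text{if }x-y=\pm e_1\pm e_2.\end{cases}
\]
The weight $t(M)$ of a matching is the product of the weights of its edges, which we call dimers. The two diagonals of a plaquette may both be occupied.

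For $A\subset\Lambda$, let $Z_\Lambda(A)$ be the total weight of the perfect matchings of $\Lambda\setminus A$, and set $Z_\Lambda=Z_\Lambda(\emptyset)$. The dimer measure and the monomer correlation are
\[
\PP_\Lambda(M)=\frac{t(M)}{Z_\Lambda},\qquad G_\Lambda(x)=\frac{Z_\Lambda(\{0,x\})}{Z_\Lambda}\quad(x\ne0).
\]
For $j=1,2$, let $\omega_j(M)\in\{0,1\}$ be the parity of the number of dimers that cross the line $x_j=-1/2$. We denote by $Z^\omega_\Lambda$ the total weight of the perfect matchings with $(\omega_1,\omega_2)=\omega$.

We call $\Lambda$ \emph{regular} if
\[
\ell\ge L_0:=1000\,\la^{-1}\log(1/\la)\qquad\text{and}\qquad\max(L_1,L_2)\le2\ell .
\]
Infinite-volume limits are taken along regular tori. A \emph{local observable} is a real function of the occupation numbers of finitely many edges, and its support is the set of endpoints of these edges. The letters $c,C$ denote positive constants that may change from line to line. They, and the constants in $O(\cdot)$, do not depend on $\la$, on the torus or on the observables.

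\subsection{Results}

The first result describes the dimers. We write $\E(\varphi;\varphi')$ for the covariance.

\begin{theorem}\label{th:1}
There is $\la_0>0$ such that the following holds for $0<\la\le\la_0$.
\begin{enumerate}
\item[(i)] As $\ell\to\infty$, $\PP_\Lambda$ converges weakly to a translation invariant measure $\PP$.
\item[(ii)] If the supports of two local observables $\varphi,\varphi'$ lie on opposite sides of $r$ consecutive rows, or of $r$ consecutive columns, then
\[
|\E(\varphi;\varphi')|\le C\|\varphi\|_\infty\|\varphi'\|_\infty e^{-c\la r}.
\]
\item[(iii)] Let $N_r$ be the number of dimers that cross the line $x_1=-1/2$ and have both endpoints in the rows $1,\dots,r$. Then $|\E(-1)^{N_r}|\le Ce^{-c\la r}$.
\item[(iv)] On a regular torus, $Z^\omega_\Lambda/Z_\Lambda=\frac14+O(e^{-c\la\ell})$ for each $\omega\in\{0,1\}^2$.
\end{enumerate}
\end{theorem}

The bound in (ii) does not depend on the size of the supports. The quantity in (iii) is known as the vison correlation. Our main result concerns the monomers.

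\begin{theorem}\label{th:2}
Let $0<\la\le\la_0$. For each $x\ne0$, the limit $G(x)=\lim_{\ell\to\infty}G_\Lambda(x)$ exists. There is a number $m=m(\la)>0$ such that, on every regular torus,
\begin{equation}\label{eq:main}
|G_\Lambda(x)-m^2|\le Ce^{-c\la|x|}\qquad\text{for all }x\neq0,
\end{equation}
and the same bound holds for $G$. Moreover,
\begin{equation}\label{eq:lower}
m^2\ge \frac{c\,\la}{\log(1/\la)}.
\end{equation}
\end{theorem}

In particular, the limit is the same on the two sublattices of $\Z^2$, whereas at $\la=0$ the correlation vanishes identically on one of them.

Deconfinement also has a thermodynamic consequence. Let $\Xi_\Lambda(z)=\sum_Az^{|A|}Z_\Lambda(A)$ be the monomer-dimer partition function.

\begin{theorem}\label{th:3}
Let $0<\la\le\la_0$ and $z>0$. Along square tori of even side,
\[
\liminf_{\ell\to\infty}\frac1{|\Lambda|}\log\frac{\Xi_\Lambda(z)}{Z_\Lambda}\ge\log(1+mz).
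\]
\end{theorem}

Since $\Xi_\Lambda$ is an even polynomial, the linear growth in $z$ means that the symmetry $z\mapsto-z$ is spontaneously broken at close packing. By \cite{HL72}, $z=0$ is the only real activity at which a singularity is possible.

\begin{remark}
Our results are restricted to small $\la$, and do not cover longer non-bipartite edges, for which the transfer matrix below is not available. We do not expect \eqref{eq:lower} to be sharp. The formula of \cite{BE} for one diagonal suggests that $m^2$ is of order $\la^{1/2}$.
\end{remark}

\section{Grassmann representation of the partition functions}\label{sec:grass}

\subsection{Kasteleyn signs on the torus}

We use the following form of Kasteleyn's theorem \cite{CR}. Consider a graph embedded in the torus so that its faces are discs. Let $K$ be a real antisymmetric matrix whose non-zero entries correspond to the edges. Suppose that the product of the entries along the counterclockwise boundary of every face is negative. Fix a perfect matching $M_0$. Then the terms of $M$ and $M_0$ in $\Pf K$ have relative sign
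\begin{equation}\label{eq:kast}
(-1)^{q([M\triangle M_0])}.
\end{equation}
Here $[\,\cdot\,]$ is the homology class modulo $2$, and $q$ satisfies $q(a+b)=q(a)+q(b)+a\cdot b$, where $a\cdot b$ is the intersection form.

We also recall an elementary rule. If two matchings differ by a single alternating cycle, their relative sign is minus the sign of the product of the entries of $K$ along that cycle.

\subsection{The quadratic action}

For functions on $\Z^2$, put
\[
(S_ju)(x)=u(x+e_j)-u(x-e_j),\qquad (C_ju)(x)=u(x+e_j)+u(x-e_j),
\]
and let $\eta$ be multiplication by $\eta(x)=(-1)^{x_1}$. Define
\begin{equation}\label{eq:K}
K=S_1+\eta S_2-\la\,\eta C_1C_2 .
\end{equation}
This operator is antisymmetric, and $|K(x,y)|=t_{xy}$ on every edge. Since $\eta$ anticommutes with $S_1$ and $C_1$, the three terms in \eqref{eq:K} anticommute pairwise. Hence $-K^2$ is translation invariant, with symbol
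\begin{equation}\label{eq:D}
D(k)=4\sin^2k_1+4\sin^2k_2+16\la^2\cos^2k_1\cos^2k_2 .
\end{equation}
For $\theta\in\{0,1\}^2$, let $K_\theta$ be the matrix on $\Lambda$ obtained by restricting $K$ to the functions with $u(x+L_je_j)=(-1)^{\theta_j}u(x)$. In Pfaffians, we order the sites row by row, from left to right.

\begin{lemma}\label{lem:sign}
For $\la>0$, $\Pf K_{(0,0)}<0$, and $\Pf K_\theta>0$ for $\theta\ne(0,0)$.
\end{lemma}

\begin{proof}
Split the space of real functions on one row as $N\oplus N^\perp$, with $N=\ker S_1$. Both summands have even dimension and are invariant under $\eta,S_1,C_1$. Making the same orthogonal change of basis in all rows leaves the Pfaffian unchanged, because $L_2$ is even. Thus $\Pf K_\theta$ is the product of the Pfaffians on $N\otimes\mathbb R^{L_2}$ and $N^\perp\otimes\mathbb R^{L_2}$, each ordered row by row.

On the second space, $S_1+s(\eta S_2-\la\eta C_1C_2)$ is invertible for all $s\in[0,1]$, by anticommutation. At $s=0$ its Pfaffian is an $L_2$-th power. So this factor is positive.

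If $\theta_1=1$, then $N=0$ and we are done. If $\theta_1=0$, then $N$ has the orthonormal basis $1/\sqrt{L_1},\ \eta/\sqrt{L_1}$. In this basis $K_\theta$ is off-diagonal, with upper block $S_2+2\la C_2$. The first factor is therefore
\[
\det(S_2+2\la C_2)=\prod_{k_2\in\frac{2\pi}{L_2}(\Z+\theta_2/2)\bmod 2\pi}(2i\sin k_2+4\la\cos k_2).
\]
The factors form conjugate pairs, except for $k_2=0,\pi$. These two occur only when $\theta_2=0$, and their product is $-16\la^2$.
\end{proof}

\subsection{Four non-Gaussian integrals}

Attach a Grassmann variable $\psi_x$ to each site of $\Lambda$, and extend it to $\Z^2$ by $\psi_{x+L_je_j}=(-1)^{\theta_j}\psi_x$. We normalize the integral by $\int D\psi\,e^{\frac12\psi K_\theta\psi}=\Pf K_\theta$. For a plaquette $p$ with corners
\[
a=x,\qquad b=x+e_1,\qquad c=x+e_1+e_2,\qquad d=x+e_2,
\]
let $\Psi_p=\psi_a\psi_b\psi_c\psi_d$. This monomial does not depend on the lift of $p$ to $\Z^2$. Define
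\begin{equation}\label{eq:calZ}
\mathcal Z_\theta=\int D\psi\,\exp\Big(\tfrac12\psi K_\theta\psi-2\la^2\sum_{p}\Psi_p\Big),
\end{equation}
where $p$ runs over the plaquettes of $\Lambda$. The next statement is the analogue of \cite[Proposition 1]{GRT}, with plaquettes in the role of cells; compare also \cite{YK}.

\begin{proposition}\label{prop:rep}
Let $s(\omega)=1$ for $\omega=(0,0)$ and $s(\omega)=-1$ otherwise. Then
\begin{equation}\label{eq:rep}
Z^\omega_\Lambda=\frac{s(\omega)}4\sum_{\theta\in\{0,1\}^2}(-1)^{\theta\cdot\omega}\mathcal Z_\theta .
\end{equation}
\end{proposition}

\begin{proof}
On the plaquette above, with $\eta=\eta(a)$,
\begin{gather*}
K(a,b)=1,\quad K(b,c)=-\eta,\quad K(c,d)=-1,\quad K(d,a)=-\eta,\\
K(a,c)=-\la\eta,\qquad K(b,d)=\la\eta .
\end{gather*}
The product along each of the triangles $abc$, $acd$, $abd$, $bcd$ equals $-\la$. So \eqref{eq:kast} applies to $K_{(0,0)}$ on every triangulation obtained by keeping one diagonal in each plaquette.

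Let $M_0$ consist of the horizontal dimers joining columns $2j$ and $2j+1$. Its sign is $+1$, and the class of $M\triangle M_0$ is determined by $\omega(M)$. Shifting one row of $M_0$ gives a matching with $\omega=(1,0)$ and sign $-1$. The matching by vertical dimers joining rows $2j$ and $2j+1$ has $\omega=(0,0)$, hence sign $+1$. Shifting one of its columns gives $\omega=(0,1)$ and sign $-1$. By the rule for $q$, the class $(1,1)$ has sign $-1$ as well. These matchings belong to every triangulation. Therefore any matching $M$ without crossing diagonals has sign $s(\omega(M))$ in $\Pf K_{(0,0)}$, and sign $s(\omega(M))(-1)^{\theta\cdot\omega(M)}$ in $\Pf K_\theta$.

Now write $X_{xy}=K(x,y)\psi_x\psi_y$. From the values above, $X_{ac}X_{bd}=\la^2\Psi_p$ and $X_{ab}X_{cd}=-\Psi_p$. Thus
\[
\exp\big(X_{ac}+X_{bd}-2\la^2\Psi_p\big)=1+X_{ac}+X_{bd}+\la^2X_{ab}X_{cd}.
\]
Insert this in \eqref{eq:calZ} and expand. The non-zero terms are indexed by the perfect matchings $M$ of our graph, with the last summand representing a pair of crossing diagonals. The term of $M$ has modulus $t(M)$. Its sign is that of the matching $M'$ obtained by replacing each crossing pair by the two horizontal sides of its plaquette. The matching $M'$ has no crossings, and $\omega(M')=\omega(M)$. Hence
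\[
\mathcal Z_\theta=\sum_\omega s(\omega)(-1)^{\theta\cdot\omega}Z^\omega_\Lambda ,
\]
and \eqref{eq:rep} follows by Fourier inversion on $\Z_2^2$.
\end{proof}

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}\label{sec:main}

The only output of the Grassmann representation that we need is the following estimate. Its proof is postponed to Section \ref{sec:exp}.

\begin{proposition}\label{prop:Z}
For all sufficiently small $\la>0$ there is a real number $f=f(\la)$ such that, whenever $|\Lambda|e^{-\la\ell/4}\le1$,
\begin{equation}\label{eq:Z}
Z^\omega_\Lambda=\tfrac12e^{f|\Lambda|}\big(1+O(|\Lambda|e^{-\la\ell/4})\big)\qquad\text{for all }\omega\in\{0,1\}^2 .
\end{equation}
\end{proposition}

Item (iv) of Theorem \ref{th:1} is an immediate consequence. For the rest, note that the exact prefactor in \eqref{eq:Z} matters: it will count the leading eigenvalues of the transfer matrix.

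\subsection{Transfer matrices}

Fix the row length $L=L_1$. The matrices below are indexed by subsets of $\Z/L\Z$.

Let $W$ be the $L\times L$ matrix with $W(j,j)=1$, $W(j,j\pm1)=\la$, and all other entries zero. It is positive definite for $\la<1/2$. Set
\[
B(S,S')=\operatorname{per}W[S,S']\quad\text{if }|S|=|S'|,\qquad B(S,S')=0\quad\text{otherwise},
\]
where per denotes the permanent. This is the total weight of the ways of matching $S$ in one row with $S'$ in the next. If $\zeta$ is a circular complex Gaussian vector with covariance $W$, Wick's rule gives
\[
B(S,S')=E\Big[\prod_{j\in S}\zeta_j\prod_{j\in S'}\bar\zeta_j\Big].
\]
So $B$ is positive definite.

For a set $A$ of sites of a row, let $R_A(S,S')$ be zero unless $A,S,S'$ are pairwise disjoint. In that case, let it be the number of perfect matchings of the remaining sites of the row by horizontal edges. Here $S$ is the set of sites matched downwards, $S'$ the set matched upwards, and $A$ the set of monomers. The matrix $R_A$ is symmetric. Define
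\[
T_A=e^{-fL}B^{1/2}R_AB^{1/2},\qquad T=T_\emptyset,\qquad R=R_\emptyset .
\]
Then $Z_\Lambda=e^{f|\Lambda|}\Tr T^{L_2}$, and monomers are inserted by replacing $T$ with $T_A$ in the corresponding rows. As $L$ is even, $T$ preserves the parity of $|S|$, and this parity is $\omega_2$. The matrix $T_{\{j\}}$ reverses it.

If $\varphi$ is an observable supported in $k$ consecutive rows, let $R_\varphi(S,S')$ be the sum of $t(M)\varphi(M)$ over the matchings of these rows that leave uncovered exactly $S$ in the bottom row and $S'$ in the top row. For $k=1$ we also require $S\cap S'=\emptyset$. Put $O_\varphi=e^{-fLk}B^{1/2}R_\varphi B^{1/2}$.

We also need twisted versions, marked by a tilde. They are defined by changing the sign of the weight of every edge that crosses $x_1=-1/2$. The matrix $\widetilde W$ is still positive definite, hence so is $\widetilde B$, and $\widetilde T$ is real symmetric. We have
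\begin{equation}\label{eq:twist}
e^{f|\Lambda|}\Tr\widetilde T^{L_2}=\sum_\omega(-1)^{\omega_1}Z^\omega_\Lambda .
\end{equation}
Finally, let $Y=e^{-fL}B^{1/2}\widetilde R\widetilde B^{1/2}$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm.

\begin{lemma}\label{lem:norm}
One has $\|T_A\|\le\|T\|$, $\|Y\|\le\|T\|$, and $\|O_\varphi\|,\|\widetilde O_\varphi\|\le\|\varphi\|_\infty\|T\|^k$.
\end{lemma}

\begin{proof}
For any real matrix $X$, $\|X\|=\lim_{n\to\infty}(\Tr(XX^{\mathsf T})^n)^{1/2n}$.

For $X=T_A$, the trace counts, up to normalization, the matchings of the $L\times2n$ torus with the columns indexed by $A$ removed. Filling these columns with vertical dimers in a fixed way is injective and preserves the weight. So $\Tr T_A^{2n}\le\Tr T^{2n}$.

In the other cases, the square roots of $B$ and $\widetilde B$ recombine inside the trace. We then use the entrywise bounds
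\[
|\widetilde B|\le B,\qquad|\widetilde R|\le R,\qquad |R_\varphi|,|\widetilde R_\varphi|\le\|\varphi\|_\infty R(BR)^{k-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:spec}
Let $L\ge L_0$. The matrix $T$ has real unit eigenvectors $\Omega_0$ and $\Omega_1$, supported on even and odd subsets respectively, with eigenvalues $1+O(e^{-c\la L})$. They are invariant under translations of the row, and $B^{1/2}\Omega_0$ and $B^{1/2}\Omega_1$ have non-negative entries. If $\Pi$ is the orthogonal projection on their span, then
\begin{align}
\|T^k-\Pi\|+\|\widetilde T^k\|&\le Ce^{-c\la k}&&\text{for }0\le k\le2L,\label{eq:op}\\
\|T^k-\Pi\|_1+\|\widetilde T^k\|_1&\le Ce^{-c\la L}&&\text{for }L/8\le k\le2L.\label{eq:tr}
\end{align}
\end{lemma}

\begin{proof}
Put $\delta=e^{-\la L/50}$, so that $\delta\le\la^{20}$. For even $n\in[L/10,2L]$, the error in \eqref{eq:Z} on the $L\times n$ torus is $O(L^2e^{-\la L/40})=O(\delta)$.

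Let $\mu_1\ge\mu_2\ge\dots$ be the moduli of the eigenvalues of $T$ on one parity class. Summing \eqref{eq:Z} over $\omega_1$ gives
\[
\sum_i\mu_i^n=1+O(\delta)\qquad\text{for these }n.
\]
Since
\[
\frac{\sum_i\mu_i^{2L}}{\sum_i\mu_i^L}\le\mu_1^L\le\sum_i\mu_i^L,
\]
we get $\mu_1^k=1+O(\delta)$ for $0\le k\le2L$. Choose an even $n_0\in[L/10,L/8]$. Then $\sum_{i\ge2}\mu_i^{n_0}\le C\delta$. It follows that $\mu_2\le e^{-c\la}$, and that $\sum_{i\ge2}\mu_i^k\le C\delta$ for all $k\ge n_0$.

Up to the factor $e^{-fL}$, the matrix $T$ is similar to $BR$, which has non-negative entries. By the Perron--Frobenius theorem, the only eigenvalue of modulus $\mu_1$ is $+\mu_1$, and its eigenvector $\Omega$ can be chosen with $B^{1/2}\Omega\ge0$. Translations commute with $B$ and $R$. They map $B^{1/2}\Omega$ to a non-negative multiple of itself with the same norm, so they fix it. This proves the statements about $T$.

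By \eqref{eq:twist} and \eqref{eq:Z}, $\Tr\widetilde T^{n_0}=O(\delta)$. As $\widetilde T$ is symmetric and $n_0$ is even, this trace equals $\|\widetilde T^{n_0}\|_1$. Both bounds on $\widetilde T$ follow.
\end{proof}

In particular, on a regular torus $\Tr T^{L_2}=2+O(e^{-c\la\ell})$, and $\|T\|^k\le C$ for $k\le2L$.

\subsection{Proof of Theorem \ref{th:1}}

Let $\Lambda$ be regular, and let $\varphi$ be supported in a square with $k\le\ell/2$ rows and columns. By the two lemmas,
\begin{equation}\label{eq:exp}
\E_\Lambda\varphi=\frac{\Tr(O_\varphi T^{L_2-k})}{\Tr T^{L_2}}=\frac12\Tr(O_\varphi\Pi)+O(\|\varphi\|_\infty e^{-c\la\ell}).
\end{equation}
The main term does not depend on $L_2$. Thus changing $L_2$, within regular tori, changes $\E_\Lambda\varphi$ by $O(\|\varphi\|_\infty e^{-c\la\ell})$. Exchanging the axes gives the same statement for $L_1$.

Every regular torus is one such step away from the $\ell\times\ell$ torus. For $L\le L'\le2L$, the square tori of sides $L$ and $L'$ are two steps apart. The errors are summable over dyadic scales, so $\E_\Lambda\varphi$ converges. Each $\PP_\Lambda$ is translation invariant, and (i) follows.

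Next we show that a local observable cannot detect the winding parities. By \eqref{eq:tr},
\begin{equation}\label{eq:indist}
\E_\Lambda\big[\varphi\,(-1)^{\omega_1}\big]=\frac{\Tr(\widetilde O_\varphi\widetilde T^{L_2-k})}{\Tr T^{L_2}}=O(\|\varphi\|_\infty e^{-c\la\ell}).
\end{equation}
Exchanging the axes, the same bound holds with $\omega_2$ in place of $\omega_1$. On the other hand, let $a_\nu=\langle\Omega_\nu,O_\varphi\Omega_\nu\rangle$ for $\nu=0,1$. Inserting the parity of $|S|$ in the trace in \eqref{eq:exp} gives
\[
\E_\Lambda\big[\varphi\,(-1)^{\omega_2}\big]=\tfrac12(a_0-a_1)+O(\|\varphi\|_\infty e^{-c\la\ell}).
\]
Together with \eqref{eq:exp}, this shows that both $a_0$ and $a_1$ converge to $\E\varphi$.

To prove (ii), we may assume that the supports are separated by $r$ rows. Define $a'_\nu$ from $\varphi'$ in the same way, and take $\ell$ large. Since $O_\varphi$ and $O_{\varphi'}$ preserve parity, \eqref{eq:op} and \eqref{eq:tr} give, with $k'$ the number of remaining rows,
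\[
\E_\Lambda(\varphi\varphi')=\frac{\Tr(O_\varphi T^rO_{\varphi'}T^{k'})}{\Tr T^{L_2}}=\frac{a_0a_0'+a_1a_1'}2+O(\|\varphi\|_\infty\|\varphi'\|_\infty e^{-c\la r}).
\]
Letting $\ell\to\infty$ proves (ii). Finally, for $2\le r\le\ell/2$,
\[
\E_\Lambda(-1)^{N_r}=\frac{\Tr(Y\widetilde T^{r-2}Y^{\mathsf T}T^{L_2-r})}{\Tr T^{L_2}}=O(e^{-c\la r}),
\]
which proves (iii). \qed

\subsection{Convergence of the monomer correlation}

The existence of $G(x)$ follows exactly as in \eqref{eq:exp}. One replaces $O_\varphi$ by the product of the matrices $T_A$ for the rows from that of $0$ to that of $x$, and bounds its norm by Lemma \ref{lem:norm}.

Set
\[
m_L=\langle\Omega_1,T_{\{j\}}\Omega_0\rangle .
\]
By Lemma \ref{lem:spec}, this number is non-negative and does not depend on $j$. Since $T_{\{j\}}$ is symmetric and reverses parity, $\Tr(T_{\{0\}}\Pi T_{\{j\}}\Pi)=2m_L^2$.

Let $\Lambda$ be regular. By reflection symmetry we may assume $0\le x_i\le L_i/2$. If $x_2\ge1$, then
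\begin{equation}\label{eq:vert}
G_\Lambda(x)=\frac{\Tr\big(T_{\{0\}}T^{x_2-1}T_{\{x_1\}}T^{L_2-x_2-1}\big)}{\Tr T^{L_2}}=m_{L_1}^2+O(e^{-c\la x_2}).
\end{equation}
Here we used \eqref{eq:tr} for the last power of $T$ in the numerator and \eqref{eq:op} for the other one. Exchanging the axes gives, if $x_1\ge1$,
\begin{equation}\label{eq:hor}
G_\Lambda(x)=m_{L_2}^2+O(e^{-c\la x_1}).
\end{equation}
Apply both formulas at the point $x=(L_1/2,L_2/2)$. We obtain
\[
|m_{L_1}^2-m_{L_2}^2|\le Ce^{-c\la L_1}\qquad\text{for even }L_0\le L_1\le L_2\le2L_1 .
\]
Summing over dyadic scales, $m_L$ converges to some $m\ge0$, and $|m_L^2-m^2|\le Ce^{-c\la L}$. Now use \eqref{eq:vert} if $x_2\ge x_1$, and \eqref{eq:hor} otherwise. This proves \eqref{eq:main}.

\subsection{Positivity of the limit}

Let $\Lambda$ be a regular $L\times L$ torus, and let $M,M'$ be independent with law $\PP_\Lambda$. Their symmetric difference is a union of vertex-disjoint alternating cycles. Write $x\leftrightarrow y$ if $x$ and $y$ belong to the same cycle.

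By Theorem \ref{th:1}(iv), $\omega_2(M)\ne\omega_2(M')$ with probability at least $1/3$. On this event, some cycle crosses the line $x_2=-1/2$ an odd number of times. That cycle winds around the torus vertically, and so it visits every row. Hence
\begin{equation}\label{eq:loops}
\sum_{x:\,x_2=0}\ \sum_{y:\,y_2=L/2}\PP_\Lambda^{\otimes2}(x\leftrightarrow y)\ge\frac13 .
\end{equation}

Fix such a pair $x,y$ and suppose that $x\leftrightarrow y$. Let $x'$ and $y'$ be their partners in $M$. Delete the dimers $xx'$ and $yy'$ from $M$. The cycle breaks into two alternating paths, each of which begins and ends with an edge of $M'$. One of them, call it $\gamma$, joins $x'$ to a site $v\in\{y,y'\}$. Let $v'$ be the other site of this pair.

Exchange the two matchings along $\gamma$. This produces a perfect matching $N$ of $\Lambda\setminus\{x,v'\}$ and a perfect matching $N'$ of $\Lambda\setminus\{x',v\}$, with
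\[
t(M)t(M')=t_{xx'}t_{yy'}\,t(N)t(N').
\]
For given $x',y',v$ the map is injective, because $\gamma$ is the component of $x'$ in $N\triangle N'$. Therefore
\[
\PP_\Lambda^{\otimes2}(x\leftrightarrow y)\le\sum_{x',y'}t_{xx'}t_{yy'}\big[G_\Lambda(y-x)G_\Lambda(y'-x')+G_\Lambda(y'-x)G_\Lambda(y-x')\big].
\]
Let $\overline G=\max_{|u|\ge L/2-2}G_\Lambda(u)$. Since $\sum_{x'}t_{xx'}=4+4\la\le5$, the right side is at most $50\,\overline G^2$. By \eqref{eq:loops}, $\overline G\ge1/(13L)$. Comparing with \eqref{eq:main},
\[
m^2\ge\frac1{13L}-Ce^{-c\la L}.
\]
Take for $L$ the smallest even integer above $C'\la^{-1}\log(1/\la)$, with $C'\ge1000$ a sufficiently large constant. For small $\la$, the second term is then at most half of the first. This proves \eqref{eq:lower} and completes the proof of Theorem \ref{th:2}. \qed

\section{Proof of Proposition \ref{prop:Z}}\label{sec:exp}

We assume $\la\le1/4$. The hypothesis $|\Lambda|e^{-\la\ell/4}\le1$ implies $\la\ell\ge1$. We will show that, for a suitable $f$,
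\begin{equation}\label{eq:goal}
\mathcal Z_\theta=-s(\theta)\exp\big(f|\Lambda|+O(|\Lambda|e^{-\la\ell/4})\big).
\end{equation}
Since $-\sum_\theta(-1)^{\theta\cdot\omega}s(\theta)=2s(\omega)$, inserting \eqref{eq:goal} in \eqref{eq:rep} gives \eqref{eq:Z}.

\subsection{The Gaussian part}

Put $\sigma(k)=(\la^2+\sin^2k_1+\sin^2k_2)^{1/2}$. We claim that
\begin{equation}\label{eq:strip}
\Re D(k+iqe_j)\ge3\sigma(k)^2\qquad\text{for real $k$, real $|q|\le\la$, and }j=1,2 .
\end{equation}
By symmetry take $j=1$. Let $s_2=\sin^2k_2$ and
\[
s_1=\Re\sin^2(k_1+iq)\ge\sin^2k_1-\sinh^2q.
\]
By \eqref{eq:D},
\[
\Re D=16\la^2+(4-16\la^2)s_2+(4-16\la^2+16\la^2s_2)s_1 .
\]
Both coefficients in parentheses lie in $[3,4]$, and $4\sinh^2q\le5\la^2$. This gives \eqref{eq:strip}.

We have $\log|\Pf K_\theta|=\frac14\sum_k\log D(k)$, where $k$ runs over the $|\Lambda|$ momenta with $k_j\in\frac{2\pi}{L_j}(\Z+\theta_j/2)$. By \eqref{eq:strip}, we can shift the contour in one variable by $\pm i\la$. The integral of $|\log D|$ on the shifted contour is bounded uniformly in $\la$. So the Fourier coefficient of $\log D$ at $x\in\Z^2$ is $O(e^{-\la|x|})$. Poisson summation and Lemma \ref{lem:sign} now give
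\begin{equation}\label{eq:gauss}
\Pf K_\theta=-s(\theta)\exp\big(f_0|\Lambda|+O(|\Lambda|e^{-\la\ell})\big),\qquad f_0=\frac14\int_{[-\pi,\pi]^2}\frac{d^2k}{(2\pi)^2}\log D(k).
\end{equation}

\subsection{Bounds on the propagator}

The propagator on $\Z^2$ is $g=-K^{-1}=K(-K^2)^{-1}$. The propagator on the torus, viewed as a function on $\Z^2\times\Z^2$, is
\begin{equation}\label{eq:images}
g_\Lambda(x,y)=\sum_{n\in\Z^2}(-1)^{\theta\cdot n}g\big(x,y+(n_1L_1,n_2L_2)\big).
\end{equation}

\begin{lemma}\label{lem:prop}
One has $|g(x,y)|\le Ce^{-\la|x-y|}$ and
\begin{equation}\label{eq:alpha}
\sup_x\sum_y|g(x,y)|e^{\la|x-y|/2}\le\alpha:=C\la^{-1}\sqrt{\log(1/\la)} .
\end{equation}
Moreover, every convex combination of $g$ and $g_\Lambda$ has the form $\langle u_x,v_y\rangle$, for vectors in a Hilbert space with $\|u_x\|,\|v_y\|\le C$.
\end{lemma}

\begin{proof}
Write $g(x,y)=\gamma_1(x-y)+\eta(x)\gamma_2(x-y)$. The symbols of $\gamma_1$ and $\gamma_2$ are
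\[
\frac{2i\sin k_1}{D(k)}\qquad\text{and}\qquad\frac{2i\sin k_2-4\la\cos k_1\cos k_2}{D(k)} .
\]
By \eqref{eq:strip}, both are bounded by $C/\sigma(k)$ after the shift $k\mapsto k\pm i\la e_j$. Since $\int\sigma^{-1}\le C$, we get the pointwise bound. Since $\int\sigma^{-2}\le C\log(1/\la)$, Parseval's identity for the four shifts gives
\[
\sum_z|\gamma_i(z)|^2e^{2\la|z|}\le C\log(1/\la).
\]
The Cauchy--Schwarz inequality and $\sum_ze^{-\la|z|}\le C\la^{-2}$ then yield \eqref{eq:alpha}.

For the last statement, use the polar decomposition $g=U|g|$, where $|g|=(-K^2)^{-1/2}$ commutes with the unitary $U$. Take $u_x=|g|^{1/2}\delta_x$ and $v_y=U|g|^{1/2}\delta_y$. Their squared norms equal $(2\pi)^{-2}\int D^{-1/2}\le C$. On the torus, the same construction gives $|\Lambda|^{-1}\sum_kD(k)^{-1/2}$. This is also at most $C$: the mesh of the momenta is at most $2\pi/\ell\le2\pi\la$, and $\sigma$ changes by a bounded factor on that scale. We extend these vectors to $x,y\in\Z^2$ with the signs prescribed by $\theta$. Convex combinations are represented by direct sums.
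\end{proof}

\subsection{The quartic term and the conclusion of the proof}

Let $\mathcal E^T$ be the truncated Gaussian Grassmann expectation with propagator $g_\Lambda$. The Taylor expansion of $\log(\mathcal Z_\theta/\Pf K_\theta)$ in the quartic coupling is $\sum_{n\ge1}b_n^\Lambda$, where
\[
b_n^\Lambda=\frac{(-2\la^2)^n}{n!}\sum_{p_1,\dots,p_n}\mathcal E^T(\Psi_{p_1};\dots;\Psi_{p_n}).
\]
We use the Battle--Brydges--Federbush--Kennedy formula in its Pfaffian form; see \cite{GM,GMT17}. Label the $4n$ fields by $a$, and let field $a$ have position $x_a$ and belong to the monomial with index $i(a)$. Then
\begin{equation}\label{eq:bbf}
\mathcal E^T(\Psi_{p_1};\dots;\Psi_{p_n})=\sum_{\mathcal T}\epsilon_{\mathcal T}\prod_{\{a,b\}\in\mathcal T}g_\Lambda(x_a,x_b)\int dP_{\mathcal T}(\tau)\,\Pf\big[\tau_{i(a)i(b)}\,g_\Lambda(x_a,x_b)\big]_{a,b\notin\mathcal T}.
\end{equation}
The sum runs over the families $\mathcal T$ of $n-1$ disjoint pairs of fields that induce a spanning tree on $\{1,\dots,n\}$. The Pfaffian is over the $2n+2$ remaining fields. The $\epsilon_{\mathcal T}$ are signs, and $P_{\mathcal T}$ is a probability measure on positive semidefinite $n\times n$ matrices $\tau$ with unit diagonal. Neither depends on the positions or on the propagator.

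By Cayley's formula there are at most $16^{n-1}n^{n-2}\le C^nn!$ families $\mathcal T$. By Lemma \ref{lem:prop}, $\Pf^2=\det$ and the Gram--Hadamard inequality, the Pfaffian in \eqref{eq:bbf} and all its sub-Pfaffians are bounded by $C^n$. This remains true if $g_\Lambda$ is replaced by any convex combination of $g$ and $g_\Lambda$.

We first lift the trees to the plane. Insert \eqref{eq:images} in each line of $\mathcal T$, and absorb the image translations into the positions of the plaquettes, starting from $p_1$. Translating a plaquette by a period multiplies each of its four fields by the same sign, so all the image signs cancel. As a result, $p_1$ runs over a fundamental domain, $p_2,\dots,p_n$ run over all plaquettes of $\Z^2$, and the tree lines carry $g$. The Pfaffian still contains $g_\Lambda$.

Summing over the positions along the tree with \eqref{eq:alpha} gives
\[
|b_n^\Lambda|\le|\Lambda|(C\la^2\alpha)^n,\qquad\text{where }\la^2\alpha=C\la\sqrt{\log(1/\la)}.
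\]
For small $\la$, the Taylor series therefore converges in a disc that contains the actual value of the coupling. So $\mathcal Z_\theta/\Pf K_\theta=\exp\sum_nb_n^\Lambda$.

Now replace $g_\Lambda$ by $g$ in the Pfaffian as well. The kernel $g$ is invariant under translations by $2e_1$ and $e_2$, and $L_1$ is even. Hence the resulting expression equals $|\Lambda|b_n$, with $b_n$ real, independent of $\Lambda$ and $\theta$, and bounded by $(C\la^2\alpha)^n$. To estimate the error, we distinguish two cases.

\emph{The union of the $n$ plaquettes has diameter greater than $\ell/2$.} Then the total length of the tree lines is at least $\ell/2-n$. Using the exponential weight in \eqref{eq:alpha}, these terms contribute at most $|\Lambda|(C\la^2\alpha)^ne^{-\la\ell/4}$ to each of the two expressions.

\emph{The diameter is at most $\ell/2$.} Then \eqref{eq:images} and the pointwise bound on $g$ give $|g_\Lambda(x_a,x_b)-g(x_a,x_b)|\le Ce^{-\la\ell/2}$ for all $a,b$. Interpolate linearly between $g$ and $g_\Lambda$. The derivative of the Pfaffian is a sum of at most $(2n+2)^2$ terms, each bounded by such a difference times a sub-Pfaffian. So the Pfaffian changes by at most $C^ne^{-\la\ell/2}$.

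Altogether,
\[
\big|b_n^\Lambda-|\Lambda|b_n\big|\le|\Lambda|(C\la^2\alpha)^ne^{-\la\ell/4}.
\]
Summing over $n$ and using \eqref{eq:gauss}, we obtain \eqref{eq:goal} with $f=f_0+\sum_{n\ge1}b_n$. \qed

\section{Proof of Theorem \ref{th:3}}\label{sec:press}

The argument is a chessboard estimate in the sense of \cite{FILS}. Let $\Lambda$ be the $L\times L$ torus, and put $T(z)=\sum_Az^{|A|}T_A$. This matrix is symmetric, and $\Xi_\Lambda(z)=e^{f|\Lambda|}\Tr T(z)^L$. Since $L$ is even, H\"older's inequality for traces gives
\begin{equation}\label{eq:holder}
\frac{\Tr(T(z)T^{L-1})}{\Tr T^L}\le\Big(\frac{\Xi_\Lambda(z)}{Z_\Lambda}\Big)^{1/L}.
\end{equation}
Up to the factor $e^{f|\Lambda|}$, the numerator on the left is the partition function with monomers allowed in one row only. Exchanging the axes, it is also the partition function with monomers allowed in one column only. Therefore
\[
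\Tr(T(z)T^{L-1})=\Tr(T+zT_{\{0\}})^L\ge\|T+zT_{\{0\}}\|^L .
\]
With $\Omega=(\Omega_0+\Omega_1)/\sqrt2$, Lemma \ref{lem:spec} and the definition of $m_L$ give
\[
\|T+zT_{\{0\}}\|\ge\langle\Omega,(T+zT_{\{0\}})\Omega\rangle=1+zm_L+O(e^{-c\la L}).
\]
Insert these two bounds in \eqref{eq:holder}, take logarithms and divide by $L$. Since $\Tr T^L\to2$ and $m_L\to m$, the theorem follows. \qed

\end{document}
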